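\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Ktop}{K^{\mathrm{top}}_*}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\proofstep}[2]{\par\medskip\noindent\emph{Step #1: #2}}

\begin{document}

\title{The Bost Conjecture for Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every countable linear group, over an arbitrary field or commutative ring, satisfies the Bost conjecture with coefficients. In fact, Lafforgue's assembly map is bijective for every unconditional completion of the group algebra, so linear groups with the rapid decay property satisfy the Baum--Connes conjecture. We also show that the Baum--Connes conjecture with coefficients holds for all countable linear groups if and only if it holds for the arithmetic groups $\SL_n(\mathbb{Z}[1/m])$ and $\SL_n(\mathbb{F}_p[s])$. Both results rest on the fact that a group of matrices over a polynomial ring acts amenably on the product of the flag varieties attached to its specializations.
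\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group and $B$ a separable $G$-$C^*$-algebra. The {\it Baum--Connes conjecture with coefficients} \cite{BCH} asks whether the assembly map
\[
\mu_r : \Ktop(G;B) \to K_*(B \rtimes_r G)
\]
is bijective for every $B$. The {\it Bost conjecture with coefficients} asks the same with the Banach algebra $\ell^1(G,B)$ in place of $B \rtimes_r G$. Lafforgue \cite{Laf02} defined an assembly map
\[
\mu_\cA : \Ktop(G;B) \to K_*(\cA(G,B))
\]
for every {\it unconditional completion} $\cA(G)$ of the group algebra, $\ell^1(G)$ being the basic example. He proved that $\mu_\cA$ is bijective for a class of groups containing the closed subgroups of finite products of reductive groups over local fields, and hence the finitely generated linear groups over global fields.

A linear group with transcendental entries need not embed discretely in any such product. For arbitrary countable linear groups, Guentner, Higson, and Weinberger \cite{GHW} proved that the assembly map is injective, and they obtained surjectivity for subgroups of $\GL_2$. Our main theorem gives surjectivity of $\mu_\cA$ in every dimension.

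\begin{theorem}\label{main}
Let $G$ be a countable subgroup of $\GL_n(R)$, where $R$ is any commutative ring, or more generally a countable group admitting a homomorphism to $\GL_n(R)$ with amenable kernel. Then
\[
\mu_\cA : \Ktop(G;B) \to K_*(\cA(G,B))
\]
is bijective for every unconditional completion $\cA(G)$ and every separable $G$-$C^*$-algebra~$B$. In particular, $G$ satisfies the Bost conjecture with coefficients.
\end{theorem}

The terminology is recalled in Section~\ref{prelim}. Theorem~\ref{main} applies to every countable subgroup, discrete or not, of a Lie group with finitely many components, since the kernel of the adjoint representation is virtually abelian. It also applies to $\SL_3(\mathbb{Z}[t])$. This group contains $\SL_3(\mathbb{Z})$ and a free abelian group of infinite rank, so it is neither a-T-menable nor a discrete subgroup of a finite product of reductive groups over local fields.

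If $G$ has the rapid decay property, then a suitable Sobolev space on $G$ is an unconditional completion with the same $K$-theory as $C^*_r(G)$ \cite{Laf00, Laf02}. We therefore obtain the following.

\begin{corollary}\label{rd}
Every finitely generated linear group with the rapid decay property satisfies the Baum--Connes conjecture with trivial coefficients.
\end{corollary}

Our method also gives information about $\mu_r$ in the absence of rapid decay. Let $\oo$ be one of the rings $\mathbb{Z}[1/m]$ or $\mathbb{F}_p[s]$. Every finitely generated linear group over a field embeds in $\SL_n(\oo[t_1, \ldots, t_d])$ for some $\oo$, $n$, and $d$ (Lemma~\ref{polynomial}). Evaluation at a point $a \in \oo^d$ is a homomorphism $g \mapsto g(a)$ from the latter group to $\SL_n(\oo)$. We call the image $G(a)$ of a subgroup $G$ a {\it specialization} of $G$.

\begin{theorem}\label{reduced}
Let $G < \SL_n(\oo[t_1, \ldots, t_d])$. If every specialization of $G$ satisfies the Baum--Connes conjecture with coefficients, then so does $G$.
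\end{theorem}

None of the evaluation maps is assumed to be injective on $G$. It follows that the Baum--Connes problem for linear groups is equivalent to its arithmetic case.

\begin{corollary}\label{arithmetic}
The Baum--Connes conjecture with coefficients holds for all countable linear groups over fields of characteristic zero if and only if it holds for all the groups $\SL_n(\mathbb{Z}[1/m])$. It holds for all countable linear groups over fields of characteristic $p>0$ if and only if it holds for all the groups $\SL_n(\mathbb{F}_p[s])$.
\end{corollary}

We do not prove the Baum--Connes conjecture for these arithmetic groups. As far as we know, it remains open for $\SL_3(\mathbb{Z})$; see \cite{GJV, Val} for surveys.

Theorems~\ref{main} and~\ref{reduced} both come from a statement in which no $K$-theory appears. The group $\SL_n(\oo)$ is a lattice in a finite product of groups over local fields, and acts on the corresponding product $Y$ of full flag varieties. For $a \in \oo^d$, let $Y_a$ be a copy of $Y$ on which $\SL_n(\oo[t_1, \ldots, t_d])$ acts through evaluation at $a$.

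\begin{theorem}\label{amenable}
The action of $\SL_n(\oo[t_1, \ldots, t_d])$ on the compact space $\prod_{a \in \oo^d} Y_a$ is amenable.
\end{theorem}

The usual way to handle transcendental entries, going back to Alperin and Shalen \cite{AS}, is to let the group act on the buildings of suitable discrete valuations. This is the starting point of \cite{GHW} and of Matsnev's approach to the Baum--Connes conjecture \cite{Mat}. Douba \cite{Dou} pointed out a gap in the latter. He showed that a finitely generated subgroup of $\SL_n(\mathbb{C})$ acts on a product of symmetric spaces and buildings in such a way that every subgroup without nontrivial unipotents acts properly. The buildings in question are in general locally infinite, so Lafforgue's theorem does not apply to them.

We do no analysis on these buildings. Instead, we show that the flag variety of a single specialization, at a very large value of $a$, carries an almost equivariant family of probability measures on the vertices of a building (Lemma~\ref{key}). The principle that large specializations approximate a valuation is familiar from the work of Morgan and Shalen \cite{MS} and Parreau \cite{Par}. Vertex stabilizers are treated through characteristic polynomials, as in \cite{AS, Dou}; unipotent elements cause no trouble here, because they are confined to an amenable kernel. Finally, Higson \cite{Hig} proved injectivity of assembly by adjoining the functions on an amenable convex $G$-space to the coefficients. By Theorem~\ref{amenable}, this can be done one specialization at a time, and Lafforgue's homotopy shows that no $K$-theory is lost at any step.

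\subsection*{Organization}
Section~\ref{prelim} fixes notation and states the results on amenable actions and assembly maps that we quote. Section~\ref{lemmas} contains the lemmas, first the geometric ones and then the $K$-theoretic ones. They are combined in Section~\ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Amenable actions}
For a countable set $I$, we write $\Prob(I) \subset \ell^1(I)$ for the set of probability measures on $I$. For a compact metrizable space $X$, we give $\Prob(X)$ the weak-$*$ topology. An action of a countable group $G$ on a compact space $X$ is {\it amenable} if, for every finite $S \subset G$ and every $\epsilon > 0$, there is a continuous map $\zeta : X \to \Prob(G)$ with
\[
\| \zeta(gx) - g \zeta(x) \|_1 \leq \epsilon \qquad (g \in S, \ x \in X).
\]
Amenability passes to subgroups of $G$, and to any compact $G$-space that maps continuously and equivariantly to $X$. It passes from $X$ to $\Prob(X)$, by integrating $\zeta$. If $G_1$ and $G_2$ act amenably on $X_1$ and $X_2$, then $G_1 \times G_2$ acts amenably on $X_1 \times X_2$.

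A countable group is {\it exact} if it acts amenably on some compact space, which may then be taken metrizable. An increasing union of exact groups is exact. If $P$ is a closed cocompact amenable subgroup of a second countable locally compact group $H$, then every discrete subgroup of $H$ acts amenably on $H/P$. For these facts, see \cite[Chapter~5]{BO}. We also need the following result of Ozawa \cite[Proposition~11]{Oza}.

\begin{theorem}\label{ozawa}
Let $G$ be a countable group, $X$ and $X'$ compact $G$-spaces, and $I$ a countable $G$-set. Suppose that
\begin{itemize}
\item for every finite $S \subset G$ and every $\epsilon > 0$, there is a Borel map $\zeta : X \to \Prob(I)$ with $\| \zeta(gx) - g\zeta(x) \|_1 \leq \epsilon$ for all $g \in S$ and $x \in X$;
\item the stabilizer of each element of $I$ acts amenably on $X'$.
\end{itemize}
Then $G$ acts amenably on $X \times X'$.
\end{theorem}

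In particular, if a countable group $G'$ acts amenably on $X$ and $G \to G'$ is a homomorphism with amenable kernel, then $G$ acts amenably on $X$. To see this, take $I = G'$ and let $X'$ be a point.

A {\it convex $G$-space} is a nonempty compact metrizable convex subset of a locally convex space, on which $G$ acts by affine homeomorphisms. A countable product of convex $G$-spaces is again one.

\subsection{Assembly maps}
All coefficient $C^*$-algebras will be separable. An {\it unconditional completion} $\cA(G)$ is a Banach algebra containing $\mathbb{C}[G]$ as a dense subalgebra, such that $\|f\|_\cA \leq \|f'\|_\cA$ whenever $|f| \leq |f'|$ pointwise. For a $G$-$C^*$-algebra $B$, the Banach algebra $\cA(G,B)$ is the completion of the algebraic crossed product for the norm $\big\| g \mapsto \|f(g)\|_B \big\|_\cA$.

In order to treat both kinds of crossed product at once, we let $\bK(B)$ stand for either $K_*(\cA(G,B))$ or $K_*(B \rtimes_r G)$, and we write $\mu_B : \Ktop(G;B) \to \bK(B)$ for the corresponding assembly map. The $K$-theory of Banach algebras is continuous for increasing unions of closed subalgebras with dense union. Hence $\bK(B) = \varinjlim \bK(B_j)$ if $B$ is the closure of an increasing union of invariant $C^*$-subalgebras $B_j$. Likewise, if $G$ is an increasing union of subgroups $G_j$, then $\bK(B)$ is the direct limit of the corresponding groups for the $G_j$. Here $\cA(G_j)$ is taken to be the closure of $\mathbb{C}[G_j]$ in $\cA(G)$.

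For a locally compact group $H$, an $H$-$C^*$-algebra $P$ is {\it proper} if there are a proper second countable locally compact $H$-space $X$ and an equivariant nondegenerate homomorphism from $C_0(X)$ to the center of the multiplier algebra of $P$. The following theorem is classical for reduced crossed products (see \cite{GJV}). For unconditional completions it is due to Lafforgue \cite[Chapter~1]{Laf02}.

\begin{theorem}\label{functor}
Each $x \in \KK^G(B,B')$ induces a map $x_* : \bK(B) \to \bK(B')$. This construction extends the functoriality of $\bK$ for equivariant $*$-homomorphisms, and is compatible with Kasparov products and with the assembly maps. If $B$ is proper, then $\mu_B$ is bijective.
\end{theorem}

For a compact $G$-space $Z$, we denote by $u$ the inclusion $B \to B \otimes C(Z)$ given by $b \mapsto b \otimes 1$.

\begin{theorem}\label{higsontu}
Let $G$ be a countable group and $Z$ a convex $G$-space.
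\begin{enumerate}[label=(\roman*)]
\item The map $u_* : \Ktop(G;B) \to \Ktop(G; B \otimes C(Z))$ is bijective for every $B$. \label{contractible}
\item If $G$ acts amenably on $Z$, then $C(Z)$ is a retract, in the category $\KK^G$, of a proper $G$-$C^*$-algebra. \label{tu}
\end{enumerate}
\end{theorem}

Part~\ref{contractible} holds because $Z$ is equivariantly contractible for every finite subgroup of $G$; see \cite[Section~3]{Hig} and \cite[Section~1]{CEO}. Part~\ref{tu} is Tu's theorem \cite[Section~9]{Tu}, applied to the amenable groupoid $G \ltimes Z$.

\subsection{The $\gamma$-element}
Let $L$ be a local field and $H = \SL_n(L)$. Using the action of $H$ on its symmetric space or building, Kasparov \cite{Kas} and Kasparov--Skandalis \cite{KS91, KS03} constructed an element $\gamma_H \in \KK^H(\mathbb{C}, \mathbb{C})$. It factors through a proper $H$-$C^*$-algebra $P$; that is,
\begin{equation}\label{gamma}
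\gamma_H = \eta \otimes_P \delta \qquad \text{with } \eta \in \KK^H(\mathbb{C}, P), \quad \delta \in \KK^H(P, \mathbb{C}).
\end{equation}
See also \cite{GJV} for this form of the construction.

A {\it length} on a locally compact group $H$ is a continuous function $\ell : H \to [0,\infty)$ with $\ell(hh') \leq \ell(h) + \ell(h')$. It is not required to be proper. Lafforgue's group $\KK^{\mathrm{ban}}_{H,\ell}(\mathbb{C},\mathbb{C})$ consists of homotopy classes of Fredholm modules built on Banach spaces, on which each $h \in H$ acts with norm at most $e^{\ell(h)}$. It receives a natural map from $\KK^H(\mathbb{C},\mathbb{C})$. We use the two halves of Lafforgue's proof separately. They are established in \cite{Laf02}, the first in Chapter~1 and the second in Chapters~2 and~3; see \cite{LafICM, Ska} for expositions.

\begin{theorem}\label{lafforgue}
\leavevmode
\begin{enumerate}[label=(\roman*)]
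\item Let $G$ be a countable group, $\ell$ a length on $G$, and $x \in \KK^G(\mathbb{C},\mathbb{C})$. Suppose that $x = 1$ in $\KK^{\mathrm{ban}}_{G,s\ell}(\mathbb{C},\mathbb{C})$ for every $s > 0$. Then $x \otimes 1_B$ acts as the identity on $K_*(\cA(G,B))$, for every unconditional completion $\cA(G)$ and every $B$. \label{descent}
\item For $H = \SL_n(L)$, there is a length $\ell$ on $H$ such that $\gamma_H = 1$ in $\KK^{\mathrm{ban}}_{H,s\ell}(\mathbb{C},\mathbb{C})$ for every $s > 0$. \label{homotopy}
\end{enumerate}
\end{theorem}

\subsection{Polynomial rings and flag varieties}\label{notation}
For a local field $L$, let $\cF(L)$ be the full flag variety of $L^n$, that is, the quotient of $\SL_n(L)$ by its upper triangular subgroup. We attach the following data to the ring $\oo$.
\begin{itemize}
\item If $\oo = \mathbb{Z}[1/m]$, let $L_\infty = \mathbb{R}$ and $\pi = 2$, and let $\cP$ consist of $\mathbb{R}$ and the fields $\mathbb{Q}_p$ with $p \mid m$.
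\item If $\oo = \mathbb{F}_p[s]$, let $L_\infty = \mathbb{F}_p((1/s))$ and $\pi = s$, and let $\cP = \{L_\infty\}$. We normalize the absolute value on $L_\infty$ by $|s| = 2$.
\end{itemize}
In both cases $|\pi| = 2$ in $L_\infty$, and $\SL_n(\oo)$ is discrete in $\prod_{L \in \cP} \SL_n(L)$. Hence $\SL_n(\oo)$ acts amenably on
\[
Y = \prod_{L \in \cP} \cF(L).
\]

Let $A = \oo[t_1, \ldots, t_d]$ and $\Gamma = \SL_n(A)$, where we assume $d \geq 1$ and $n \geq 2$. Let $E$ be the fraction field of $A$, and let $\deg$ denote total degree in the variables $t_j$. The ring
\[
\cO = \{ f/f' \; : \; f, f' \in A, \ f' \neq 0, \ \deg f \leq \deg f' \} \subset E
\]
is a discrete valuation ring with uniformizer $1/t_1$, and $\cO \cap A = \oo$. A {\it lattice} is a finitely generated $\cO$-submodule of $E^n$ that spans $E^n$. The lattices form a countable $\Gamma$-set, which we denote by $\cL$.

The degree of a vector or matrix over $A$ is the largest degree of an entry. Similarly, the absolute value of a vector or matrix over $L_\infty$ is the largest absolute value of an entry.

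\section{Lemmata}\label{lemmas}

The first lemma is standard commutative algebra. We include the argument for convenience.

\begin{lemma}\label{polynomial}
Let $R$ be a finitely generated integral domain. Then $\GL_n(R)$ embeds in $\SL_N(\oo[t_1, \ldots, t_d])$ for some $N$ and $d$. Here $\oo = \mathbb{Z}[1/m]$ for some $m$ if $R$ has characteristic zero, and $\oo = \mathbb{F}_p[s]$ if $R$ has characteristic $p$.
\end{lemma}

\begin{proof}
We are free to invert finitely many nonzero elements of $R$. By generic smoothness, we may thus assume that $R$ is regular. By Noether normalization, after inverting an integer in the case of characteristic zero, we may assume that $R$ is finite over a subring $A_0$ that is a polynomial ring over $\mathbb{Z}[1/m]$ or over $\mathbb{F}_p$.

Since $A_0$ is normal and $R$ is a domain, every prime of $R$ has the same height as its contraction to $A_0$. Both rings are regular, so $R$ is flat over $A_0$ by \cite[Theorem~23.1]{Mats}, and hence projective. Therefore $R^n$ is a direct summand of a free $A_0$-module of some finite rank $N-1$. Extending automorphisms by the identity on a complement gives
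\[
\GL_n(R) \hookrightarrow \GL_{N-1}(A_0) \hookrightarrow \SL_N(A_0).
\]
Finally, $A_0$ embeds in $\oo[t_1, \ldots, t_d]$ for $d$ large enough.
\end{proof}

In the next three lemmas we use the notation of Section~\ref{notation}. We begin by choosing specializations that approximate the degree valuation. For $i \geq 1$, put
\[
a_i = \big( \pi^{i^{d+1}+i}, \ \pi^{i^{d+1}+i^2}, \ \ldots, \ \pi^{i^{d+1}+i^d} \big) \in \oo^d, \qquad q_i = 2^{i^{d+1}}.
\]

\begin{lemma}\label{degree}
For every nonzero $f \in A$, we have $\log |f(a_i)| / \log q_i \to \deg f$ as $i \to \infty$, the absolute value being that of $L_\infty$.
\end{lemma}

\begin{proof}
The monomial $t^\alpha$ evaluates at $a_i$ to $\pi^{e_\alpha(i)}$, where
\[
e_\alpha(i) = (\alpha_1 + \cdots + \alpha_d)\, i^{d+1} + \sum_{j=1}^d \alpha_j\, i^j .
\]
If $\alpha \neq \alpha'$, then $e_\alpha - e_{\alpha'}$ is a nonconstant polynomial in $i$, and so tends to $\pm\infty$. Thus $f$ has a term $c\, t^\alpha$ for which $f(a_i) / (c\, \pi^{e_\alpha(i)}) \to 1$. Comparing coefficients of $i^{d+1}$ shows that this term has degree $\deg f$.
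\end{proof}

The following lemma is the heart of the paper. A flag determines a Weyl chamber of norms on $L_\infty^n$. To each of these norms we associate the lattice spanned by those vectors in a finite subset of $A^n$ whose specializations are short. We then average over the norm and over the finite subset.

\begin{lemma}\label{key}
For every finite $S \subset \Gamma$ and every $\epsilon > 0$, there are a point $a \in \oo^d$ and a Borel map $\zeta : \cF(L_\infty) \to \Prob(\cL)$ such that
\[
\| \zeta(g(a) y) - g \zeta(y) \|_1 \leq \epsilon \qquad (g \in S, \ y \in \cF(L_\infty)).
\]
\end{lemma}

\begin{proof}
We may assume that $S$ is symmetric and contains the identity.

\proofstep{1}{choice of constants.}
Choose positive integers $D$, $M$, $C$, $J$, in this order, so that $\deg g \leq D - 2$ for all $g \in S$ and
\[
M \geq 4D, \qquad \frac{2nD}{M} \leq \frac{\epsilon}{2}, \qquad C = (2n+1)M + 2, \qquad \frac{4nC}{J} \leq \frac{\epsilon}{2}.
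\]
Let $V_0 \subset A^n$ be the standard basis and put $V_{l+1} = S V_l$. These sets form an increasing sequence of finite sets of nonzero vectors. By Lemma~\ref{degree}, we can take $i$ so large that $a = a_i$ and $q = q_i$ satisfy
\begin{equation}\label{large}
\begin{aligned}
q &\geq n^{J+2}, \\
|g(a)| &\leq q^{D-1} && \text{for all } g \in S, \\
|f(a)| &\geq q^{\deg f - 1} && \text{for all } f \in V_{J+1}.
\end{aligned}
\end{equation}

\proofstep{2}{norms attached to a flag.}
Let $U$ be $\mathrm{SO}(n)$ if $L_\infty = \mathbb{R}$, and $\SL_n(\mathbb{F}_p[[1/s]])$ otherwise. Every element of $U$ has absolute value at most $1$, and $U$ acts transitively on $\cF(L_\infty)$. Choose a Borel map $\kappa : \cF(L_\infty) \to U$ such that $\kappa(y)$ takes the standard flag to $y$. For $y \in \cF(L_\infty)$ and $c \in \mathbb{R}^n$, define a norm on $L_\infty^n$ by
\[
N_{y,c}(x) = \max_{1 \leq j \leq n} q^{c_j} \, \big| (\kappa(y)^{-1} x)_j \big|.
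\]
Call $c$ {\it admissible} if
\[
c_1 \geq -(2n+1)M, \qquad c_n \leq 0, \qquad c_{j+1} \geq c_j + 2D \quad (1 \leq j < n).
\]

Fix $g \in S$ and $y \in \cF(L_\infty)$, and write $y' = g(a) y$. The matrix
\[
b = \kappa(y')^{-1} g(a) \kappa(y)
\]
is upper triangular, and $|b| \leq n^2 q^{D-1} \leq q^D$ by \eqref{large}. The matrix attached in the same way to $g^{-1}$ and $y'$ is $b^{-1}$, so $|b^{-1}| \leq q^D$ as well. We may therefore write $|b_{jj}| = q^{\beta_j}$, where $\beta = \beta(g,y) \in [-D,D]^n$.

If $c$ is admissible, then
\[
q^{c_j - \beta_j} |b_{jk}| \leq q^{c_k} \qquad (j \leq k).
\]
Indeed, equality holds for $j = k$, and for $j < k$ the left side is at most $q^{c_j + 2D}$. Since $\kappa(y')^{-1} g(a) x = b\, \kappa(y)^{-1} x$, it follows that $N_{y', c - \beta}(g(a) x) \leq n N_{y,c}(x)$. If $c - \beta$ is also admissible, we may apply the same argument to $g^{-1}$, $y'$, and $c - \beta$. In that case,
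\begin{equation}\label{norms}
n^{-1} N_{y,c}(x) \leq N_{y', c - \beta}(g(a) x) \leq n N_{y,c}(x) \qquad (x \in L_\infty^n).
\end{equation}

\proofstep{3}{lattices attached to a flag.}
For any flag $y$, any admissible $c$, and $0 \leq l \leq J+1$, let $\Lambda_l(y,c) \subset E^n$ be the $\cO$-span of the finite set
\[
\{ f \in V_l \; : \; N_{y,c}(f(a)) \leq n^l \}.
\]
These modules increase with $l$. We claim that
\begin{equation}\label{bounded}
\cO^n \subset \Lambda_l(y,c) \subset t_1^C \cO^n .
\end{equation}
The first inclusion holds because all the $c_j$ are nonpositive, so that the standard basis vectors have norm at most $1$. For the second, suppose that $f \in V_{J+1}$ and $N_{y,c}(f(a)) \leq n^{J+1}$. Then $|\kappa(y)^{-1} f(a)| \leq n^{J+1} q^{(2n+1)M}$, and so by \eqref{large},
\[
q^{\deg f - 1} \leq |f(a)| \leq n^{J+2} q^{(2n+1)M} \leq q^{(2n+1)M + 1}.
\]
Hence $\deg f \leq C$, which proves the claim.

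In particular, each $\Lambda_l(y,c)$ is a lattice. The $\cO$-module $t_1^C \cO^n / \cO^n$ has length $nC$, so by \eqref{bounded} the chain $\Lambda_0(y,c) \subset \cdots \subset \Lambda_{J+1}(y,c)$ has at most $nC$ strict inclusions.

Now let $g$, $y'$, and $\beta$ be as in Step~2, and suppose that $c$ and $c - \beta$ are admissible. We have $g^{\pm 1} V_l \subset V_{l+1}$ and $(gf)(a) = g(a) f(a)$. Thus \eqref{norms} gives
\[
g \Lambda_{l-1}(y,c) \subset \Lambda_l(y', c - \beta) \subset g \Lambda_{l+1}(y,c) \qquad (1 \leq l \leq J).
\]
The two outer lattices coincide for all but at most $2nC$ values of $l$. Consequently,
\begin{equation}\label{equal}
\Lambda_l(y', c - \beta) = g \Lambda_l(y,c) \quad \text{for all but at most $2nC$ values of } l \in \{1, \ldots, J\}.
\end{equation}

\proofstep{4}{averaging.}
Consider the cube
\[
\Omega = \prod_{j=1}^n \big[ (2j - 2n - 2)M, \ (2j - 2n - 1)M \big] \subset \mathbb{R}^n .
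\]
Since $M \geq 4D$, every point of $\Omega + [-D,D]^n$ is admissible. Writing $[\Lambda]$ for the point mass at a lattice $\Lambda$, we define
\[
\zeta(y) = \frac{1}{J M^n} \sum_{l=1}^J \int_\Omega [\Lambda_l(y,c)] \, dc \ \in \Prob(\cL).
\]
Each map $(y,c) \mapsto \Lambda_l(y,c)$ is Borel and takes finitely many values, so $\zeta$ is Borel.

With $g$, $y'$, and $\beta$ as before, put
\[
\nu = \frac{1}{J M^n} \sum_{l=1}^J \int_\Omega [\Lambda_l(y', c - \beta)] \, dc .
\]
By \eqref{equal}, we have $\| \nu - g \zeta(y) \|_1 \leq 4nC/J \leq \epsilon/2$. On the other hand, $\nu$ is obtained from $\zeta(y')$ by replacing $\Omega$ with $\Omega - \beta$. Hence
\[
\| \nu - \zeta(y') \|_1 \leq \frac{\mathrm{vol}\big(\Omega \,\triangle\, (\Omega - \beta)\big)}{M^n} \leq \frac{2nD}{M} \leq \frac{\epsilon}{2}.
\]
The lemma follows from the triangle inequality.
\end{proof}

For stabilizers of lattices, one specialization is enough.

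\begin{lemma}\label{stabilizer}
The stabilizer in $\Gamma$ of any lattice acts amenably on $Y_0$.
\end{lemma}

\begin{proof}
Let $\Delta$ be such a stabilizer and let $g \in \Delta$. A lattice is a free $\cO$-module of rank $n$, so the characteristic polynomial of $g$ has coefficients in $\cO \cap A = \oo$. It therefore equals the characteristic polynomial of $g(0)$. Thus the kernel of the evaluation map $\Delta \to \SL_n(\oo)$ at $0$ consists of unipotent matrices, and is nilpotent by Kolchin's theorem. Since $\SL_n(\oo)$ acts amenably on $Y$, the remark following Theorem~\ref{ozawa} finishes the proof.
\end{proof}

We turn to $K$-theory. In the remaining lemmas, $G$ is an arbitrary countable group. The first of them is the argument of \cite{Hig}, read as a criterion for surjectivity.

\begin{lemma}\label{criterion}
Suppose that $G$ acts amenably on a convex $G$-space $Z$. For each $B$, the map $\mu_B$ is bijective if and only if $u_* : \bK(B) \to \bK(B \otimes C(Z))$ is injective.
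\end{lemma}

\begin{proof}
Consider the commutative diagram
\begin{equation}\label{diagram}
\begin{tikzcd}[column sep=huge]
\Ktop(G;B) \arrow{r}{\mu_B} \arrow{d}{u_*} & \bK(B) \arrow{d}{u_*} \\
\Ktop(G; B \otimes C(Z)) \arrow{r}{\mu_{B \otimes C(Z)}} & \bK(B \otimes C(Z)).
\end{tikzcd}
\end{equation}
The left arrow is bijective by Theorem~\ref{higsontu}\ref{contractible}. By Theorem~\ref{higsontu}\ref{tu}, the algebra $B \otimes C(Z)$ is a retract in $\KK^G$ of $B \otimes P$ for some proper algebra $P$, and $B \otimes P$ is again proper. By Theorem~\ref{functor}, the bottom arrow is then a retract of a bijection, hence a bijection. Thus $u_* \circ \mu_B$ is bijective, and the lemma follows.
\end{proof}

This criterion behaves well under two kinds of limit.

\begin{lemma}\label{product}
Let $Z_1, Z_2, \ldots$ be convex $G$-spaces such that $G$ acts amenably on $Z = \prod_r Z_r$. Suppose that $u_* : \bK(B) \to \bK(B \otimes C(Z_r))$ is injective for all $r$ and all $B$. Then $\mu_B$ is bijective for all $B$.
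\end{lemma}

\begin{proof}
Put $B_0 = B$ and $B_r = B_{r-1} \otimes C(Z_r)$. By hypothesis, each map $\bK(B_{r-1}) \to \bK(B_r)$ is injective. The $B_r$ form an increasing sequence of invariant subalgebras of $B \otimes C(Z)$ with dense union. Hence the map
\[
\bK(B) \to \varinjlim \bK(B_r) = \bK(B \otimes C(Z))
\]
is injective, and Lemma~\ref{criterion} applies.
\end{proof}

\begin{lemma}\label{union}
Let $G$ be an increasing union of exact subgroups $G_j$, and let $B$ be a $G$-$C^*$-algebra. If $\mu_B$ is bijective for each $G_j$, then $\mu_B$ is bijective for $G$.
\end{lemma}

\begin{proof}
The group $G$ is exact, so it acts amenably on a compact metrizable space $X$, and hence on the convex $G$-space $Z = \Prob(X)$. By Lemma~\ref{criterion}, the map $u_* : \bK(B) \to \bK(B \otimes C(Z))$ is injective for each $G_j$. Passing to the direct limit, we see that it is injective for $G$. Now apply Lemma~\ref{criterion} to $G$.
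\end{proof}

It remains to check the hypothesis of Lemma~\ref{product} for a single factor. We do this first for unconditional completions. It is important that the homomorphism in the next lemma may have a large kernel.

\begin{lemma}\label{banach}
Let $L$ be a local field and $\varphi : G \to \SL_n(L)$ any homomorphism, and let $G$ act on $Z = \Prob(\cF(L))$ through $\varphi$. Then
\[
u_* : K_*(\cA(G,B)) \to K_*(\cA(G, B \otimes C(Z)))
\]
is injective for every unconditional completion $\cA(G)$ and every $B$.
\end{lemma}

\begin{proof}
Let $H = \SL_n(L)$. We first show that $\gamma_H$ factors through $u : \mathbb{C} \to C(Z)$. Let $P$, $\eta$, and $\delta$ be as in \eqref{gamma}, and let $X$ be a proper $H$-space witnessing the properness of $P$. Choose a cutoff function $\chi : X \to [0,\infty)$. Thus $\chi$ is continuous, its support meets the $H$-saturation of each compact set in a compact set, and $\int_H \chi(h^{-1}x) \, dh = 1$ for all $x$. Fix $z_0 \in Z$. Then
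\[
\xi(x) = \int_H \chi(h^{-1} x) \, h z_0 \, dh
\]
defines a continuous equivariant map $\xi : X \to Z$. Bounded continuous functions on $X$ act on $P$ as central multipliers. We thus obtain an equivariant $*$-homomorphism
\[
\theta : C(Z) \otimes P \to P, \qquad \theta(f \otimes p) = (f \circ \xi) \, p,
\]
with $\theta(1 \otimes p) = p$. Put
\[
\tau = (1_{C(Z)} \otimes \eta) \otimes_{C(Z) \otimes P} [\theta] \otimes_P \delta \ \in \KK^H(C(Z), \mathbb{C}).
\]
Then $[u] \otimes_{C(Z)} \tau = \eta \otimes_P \delta = \gamma_H$.

Now pull everything back along $\varphi$. By Theorem~\ref{functor}, we have
\[
(\varphi^* \tau \otimes 1_B)_* \circ u_* = (\varphi^* \gamma_H \otimes 1_B)_*
\]
on $K_*(\cA(G,B))$. Let $\ell$ be the length on $H$ given by Theorem~\ref{lafforgue}\ref{homotopy}. Composing the representations of $H$ with $\varphi$ turns cycles and homotopies for $(H, s\ell)$ into cycles and homotopies for $(G, s\ell \circ \varphi)$. Hence $\varphi^* \gamma_H = 1$ in $\KK^{\mathrm{ban}}_{G, s \ell \circ \varphi}(\mathbb{C}, \mathbb{C})$ for every $s > 0$. By Theorem~\ref{lafforgue}\ref{descent}, the map $(\varphi^* \gamma_H \otimes 1_B)_*$ is the identity. Thus $u_*$ has a left inverse.
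\end{proof}

For reduced crossed products, we replace Lafforgue's homotopy with a hypothesis on the target group.

\begin{lemma}\label{quotient}
Let $Q$ be a countable group satisfying the Baum--Connes conjecture with coefficients, and let $Z$ be a convex $Q$-space. Let $G$ act on $Z$ through a homomorphism $\varphi : G \to Q$. Then
\[
u_* : K_*(B \rtimes_r G) \to K_*((B \otimes C(Z)) \rtimes_r G)
\]
is bijective for every $G$-$C^*$-algebra $B$.
\end{lemma}

\begin{proof}
Let $G$ act on $Q$ by left translation through $\varphi$, and let $Q$ act on itself by right translation. These actions commute, so
\[
\widehat{B} = (C_0(Q) \otimes B) \rtimes_r G
\]
is a $Q$-$C^*$-algebra. Interchanging the two crossed products gives isomorphisms, natural in $B$,
\[
\widehat{B} \rtimes_r Q \ \cong \ (\mathcal{K}(\ell^2 Q) \otimes B) \rtimes_r G \ \cong \ \mathcal{K}(\ell^2 Q) \otimes (B \rtimes_r G).
\]
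The second holds because the action of $G$ on the compact operators $\mathcal{K}(\ell^2 Q)$ is implemented by a unitary representation.

The homeomorphism $(x,z) \mapsto (x, x^{-1} z)$ of $Q \times Z$ transforms the diagonal action of $G$ into the action on the first factor alone. It transforms the action of $Q$ on the first factor into the diagonal action. It therefore induces a $Q$-equivariant isomorphism
\[
\widehat{B \otimes C(Z)} \ \cong \ \widehat{B} \otimes C(Z)
\]
compatible with $u$. The map in the lemma is thus identified with
\[
u_* : K_*(\widehat{B} \rtimes_r Q) \to K_*((\widehat{B} \otimes C(Z)) \rtimes_r Q).
\]
This is the right arrow of the diagram \eqref{diagram}, written for $Q$ and $\widehat{B}$. The horizontal arrows of that diagram are bijective by hypothesis, and the left arrow is bijective by Theorem~\ref{higsontu}\ref{contractible}.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{reduced}, and \ref{amenable}}\label{proofs}

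\begin{proof}[Proof of Theorem \ref{amenable}]
There is nothing to prove if $d = 0$ or $n = 1$, so we may use the notation of Section~\ref{notation}. Let $X = \prod_{a \in \oo^d} Y_a$. For each $a$, there is a continuous projection $X \to \cF(L_\infty)$ that is equivariant when $\Gamma$ acts on the target through evaluation at $a$. Composing these projections with the maps of Lemma~\ref{key}, we see that the first hypothesis of Theorem~\ref{ozawa} holds for $X$ and $I = \cL$. The second hypothesis holds for $X' = Y_0$ by Lemma~\ref{stabilizer}. Hence $\Gamma$ acts amenably on $X \times Y_0$. Since $X$ maps continuously and equivariantly to $X \times Y_0$, the action on $X$ is amenable.
\end{proof}

For $a \in \oo^d$ and $L \in \cP$, let $Z_{a,L}$ be the convex space $\Prob(\cF(L))$, on which $\Gamma$ acts through the composition
\[
\Gamma \xrightarrow{\ g \mapsto g(a) \ } \SL_n(\oo) \subset \SL_n(L).
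\]
Taking product measures defines a continuous equivariant map from $\prod_{a,L} Z_{a,L}$ to $\Prob(\prod_a Y_a)$. Theorem~\ref{amenable} therefore has the following consequence.

\begin{corollary}\label{convex}
The group $\Gamma$ acts amenably on the countable product $\prod_{a,L} Z_{a,L}$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\rho : G \to \GL_n(R)$ be a homomorphism with amenable kernel. Suppose first that $G$ is finitely generated. We may then assume that the ring $R$ is finitely generated, hence Noetherian. Let $\mathfrak{p}_1, \ldots, \mathfrak{p}_k$ be its minimal primes. Their intersection is a nilpotent ideal, so the homomorphism
\[
\GL_n(R) \to \prod_{j=1}^k \GL_n(R/\mathfrak{p}_j)
\]
has nilpotent kernel. By Lemma~\ref{polynomial}, we obtain a homomorphism with amenable kernel
\[
G \to \Gamma_1 \times \cdots \times \Gamma_k ,
\]
where each $\Gamma_j$ is a group of the form considered in Section~\ref{notation}.

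Apply Corollary~\ref{convex} to each $\Gamma_j$, and then apply the remark following Theorem~\ref{ozawa}. We conclude that $G$ acts amenably on a countable product $\prod_r Z_r$ with the following property: each $Z_r$ is the space of probability measures on the flag variety of some $\SL_{n_r}(L_r)$, with $L_r$ a local field, and $G$ acts on $Z_r$ through a homomorphism to $\SL_{n_r}(L_r)$. By Lemmas~\ref{banach} and~\ref{product}, the map $\mu_\cA$ is bijective for every $\cA(G)$ and every $B$. The argument also shows that $G$ is exact.

In general, $G$ is an increasing union of finitely generated subgroups, and the restriction of $\rho$ to each of them has amenable kernel. The theorem follows from the finitely generated case and Lemma~\ref{union}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rd}]
Let $\ell$ be a word length on $G$. By \cite[Section~1]{Laf00}, for $s$ sufficiently large, a constant multiple of the norm $\| (1+\ell)^s f \|_2$ defines an unconditional completion $\cA(G) \subset C^*_r(G)$, and this inclusion induces an isomorphism in $K$-theory. The composition of $\mu_\cA$ with that isomorphism is $\mu_r$ \cite[Chapter~1]{Laf02}. Now apply Theorem~\ref{main} with $B = \mathbb{C}$.
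\end{proof}

\begin{proof}[Proof of Theorem \ref{reduced}]
We may assume that $d \geq 1$ and $n \geq 2$. By Corollary~\ref{convex}, the group $G$ acts amenably on $\prod_{a,L} Z_{a,L}$. Its action on $Z_{a,L}$ factors through $G(a)$, which satisfies the Baum--Connes conjecture with coefficients by assumption. Lemma~\ref{quotient} thus verifies the hypothesis of Lemma~\ref{product} for $\bK(B) = K_*(B \rtimes_r G)$. Hence $\mu_r$ is bijective for every $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{arithmetic}]
In each characteristic, one implication is trivial. For the other, let $G$ be a finitely generated linear group over a field of the given characteristic. By Lemma~\ref{polynomial}, we may assume that $G < \SL_n(\oo[t_1, \ldots, t_d])$ for a ring $\oo$ of that characteristic. The Baum--Connes conjecture with coefficients passes to subgroups \cite{CE}, so it holds for every specialization $G(a) < \SL_n(\oo)$. By Theorem~\ref{reduced}, it holds for $G$. Since $G$ is exact by Theorem~\ref{amenable}, Lemma~\ref{union} extends the conclusion to all countable linear groups over such fields.
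\end{proof}

\end{document}
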